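\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb R}
\newcommand\del{\partial}
\newcommand\eps{\epsilon}
\newcommand\vp{\varpi}
\newcommand\ob{\overline\omega}
\newcommand\Xcal{\mathcal X}
\newcommand\Ocal{\mathcal O}
\newcommand\Ccal{\mathcal C}
\newcommand\Scal{\mathcal S}
\newcommand\Lcal{\mathcal L}
\newcommand\fa{\mathfrak a}
\newcommand\fn{\mathfrak n}
\newcommand\jx{\langle x\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[Rotating relativistic stars with vacuum]
{Existence and global continuation of rotating relativistic stars with a physical vacuum boundary}
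\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 83C55. Secondary 35R35, 35Q75, 85A15}
\keywords{Einstein--Euler equations, rotating star, physical vacuum, free boundary, a priori estimate}

\begin{abstract}
We construct rigidly rotating gaseous stars in general relativity, with no smallness condition on the gravitational field. Every static star of finite radius, whatever its central pressure, lies on a curve of asymptotically flat rotating solutions of the Einstein--Euler equations with a physical vacuum boundary. The curve extends to a connected family which continues until the physical vacuum condition degenerates or the redshift becomes infinite. The main step is an a priori estimate: a lower bound on the lapse controls the spatial metric, independently of the equation of state, the angular velocity and the shape of the star. We also give equations of state for which the family reaches a star with a freely falling point on its surface.
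\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with a self-gravitating relativistic gas, governed by the Einstein--Euler system
\begin{equation}\label{EE}
\Ric(\mathbf g)-\tfrac12R(\mathbf g)\,\mathbf g=8\pi\big((\rho+p)\,u\otimes u+p\,\mathbf g\big).
\end{equation}
The unknowns are an asymptotically flat Lorentzian metric $\mathbf g$ on $\RR\times\RR^3$, the energy density $\rho\geq0$ and the unit timelike velocity $u$. The pressure $p$ is a given function of $\rho$. We look for \emph{rigidly rotating stars}: the metric has commuting Killing fields $\del_t$ and $\del_\varphi$, the gas fills a bounded region $D\subset\RR^3$, and
\[
u\ \text{ is parallel to }\ \del_t+\Omega\,\del_\varphi
\]
for a constant angular velocity $\Omega$. The region $D$ is unknown. Its boundary is called a \emph{physical vacuum} if the logarithm $y$ of the specific enthalpy satisfies
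\begin{equation}\label{PV}
\underline C\,\dist(x,\del D)\leq y(x)\leq\overline C\,\dist(x,\del D),\qquad x\in D,
\end{equation}
with positive constants. For a polytropic gas $y$ is comparable to the squared sound speed, and \eqref{PV} is the condition under which Jang, LeFloch and Masmoudi \cite{JLM} studied relativistic flows with vacuum. Stars in equilibrium are a principal motivation for this condition.

We first recall what is known for Newtonian gases. The evolution problem under \eqref{PV} was solved by Coutand and Shkoller \cite{CS} and by Jang and Masmoudi \cite{JM}. Rotating stars were constructed variationally by Auchmuty and Beals \cite{AB}, and perturbatively by Lichtenstein \cite{Li} and by Jang and Makino \cite{JMa}. Strauss and Wu \cite{SW} used degree theory to continue slowly rotating stars to a global family. Their work is the model for our continuation argument.

In special relativity, the a priori estimates of \cite{JLM,HSS} were followed by the well-posedness theory of Disconzi, Ifrim and Tataru \cite{DIT} and by the global solutions of \cite{DHL}. In general relativity, static spherical stars and their radial stability are understood for all central pressures \cite{RS,RR,HL}. Much less has been proved about rotating stars. Heilig \cite{He} and Makino \cite{Ma} constructed solutions close to the Newtonian limit, and the results for elastic bodies \cite{ABS} and collisionless matter \cite{AKR} are also weak-field results. In strong fields one has Hartle's formal expansion in $\Omega$ \cite{Ha} and the linearized analysis of K\"unzle and Savage \cite{KS}. Mars, Reina and Vera \cite{MRV} proved that the perturbation equations can be solved to second order. Numerical sequences of rotating stars, which end by shedding mass or approach a black hole, are described in \cite{FS,MAKNP}. To our knowledge, the existence of rotating gaseous stars outside the weak-field regime has remained open, even for small $\Omega$.

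Our purpose is to prove existence in strong fields and then to leave the perturbative regime. We show that every static star of finite radius can be set in rotation, keeping its maximal pressure fixed. The resulting family can be continued as long as two quantities stay away from zero: the constant $\underline C$ in \eqref{PV} and the minimum of the lapse. No assumption is needed on the size of the star, its angular velocity or the norms of the metric, since these are all estimated in terms of the two quantities.

The paper is organized as follows. Section~\ref{sec:2} turns \eqref{EE} into a fixed point problem for a semilinear elliptic system. Section~\ref{sec:3} contains the main theorem and its proof. In Section~\ref{sec:4} we exhibit families that do end with the failure of \eqref{PV}, and we state what remains open.

\section{Elliptic formulation for rotating relativistic fluids}\label{sec:2}

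\subsection{Equations of state}

We use $y=\int_0^pdp/(\rho+p)$ as the thermodynamic variable, so that
\[
p=P(y),\qquad \rho=P'(y)-P(y).
\]
We assume that, for some $\lambda\in(0,1)$,
\begin{equation}\label{EOS}
P\in C^{2,\lambda}_{\rm loc}(\RR),\qquad P=0\ \text{ on }(-\infty,0],\qquad P''>P'>P>0\ \text{ on }(0,\infty).
\end{equation}
The inequalities say that $p$ and $\rho$ are positive and increase together. Examples are the laws
\begin{equation}\label{poly}
p=n^\gamma,\qquad\rho=n+a\,n^\gamma,\qquad a\geq0,\quad 1<\gamma<2,
\end{equation}
which include that of \cite{JLM}. For them $P$ is $y_+^{\gamma/(\gamma-1)}$ times a smooth positive function.

\subsection{Static stars}

In terms of the area radius $R$, the static spherical solution with central value $\kappa>0$ is given by the Tolman--Oppenheimer--Volkoff equations
\begin{equation}\label{TOV}
\frac{dm}{dR}=4\pi R^2\rho,\qquad\frac{dy}{dR}=-\frac{m+4\pi R^3p}{R(R-2m)},\qquad m(0)=0,\quad y(0)=\kappa.
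\end{equation}
The solution is global, $2m<R$, and $y$ is strictly decreasing \cite{RS,RR}. The star has \emph{finite radius} if $y$ has a zero. For the laws \eqref{poly} with $\gamma>4/3$ this holds for every $\kappa>0$ \cite{RR}. For a star of finite radius the lapse is $e^{c_0-y}$, where $c_0=y(\infty)<0$.

\subsection{Quasi-isotropic coordinates and notation}

Let $(\vp,z,\varphi)$ be cylindrical coordinates on $\RR^3$. Following \cite{BW,BGSM}, we write
\begin{equation}\label{metric}
\mathbf g=-e^{2\nu}dt^2+W^2e^{-2\nu}(d\varphi-\omega\,dt)^2+e^{2\mu}(d\vp^2+dz^2),
\end{equation}
and we set
\[
N=e^\nu,\qquad W=\vp B,\qquad B=e^b,\qquad \zeta=\mu+\nu,\qquad\ob=\Omega-\omega.
\]
The unknowns $\nu,b,\omega,\zeta$ are functions of $(\vp,z)\in\RR^2$, even in each variable. We also regard them as functions on $\RR^n$, $n=3,4,5$, with $\vp$ the distance to the $z$-axis. The Laplacian of $\RR^n$ is then
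\[
\Delta_n=\del_\vp^2+(n-2)\vp^{-1}\del_\vp+\del_z^2,
\]
and $\dv_n$ is the corresponding divergence. Gradients are Euclidean, $Q(x,r)$ is a Euclidean ball, $\avg$ denotes the Lebesgue mean, and $\jx=(1+|x|^2)^{1/2}$.

The speed of the gas relative to the slices, its Lorentz factor, and minus the squared length of $\del_t+\Omega\del_\varphi$ are
\[
v=We^{-2\nu}\ob,\qquad\Gamma=(1-v^2)^{-1/2},\qquad F=e^{2\nu}(1-v^2).
\]
The Euler equations for a rigid rotation are satisfied if, for a constant $c$,
\begin{equation}\label{euler}
y=c-\tfrac12\log F=c-\nu+\log\Gamma\qquad\text{in }D.
\end{equation}
If $\Omega\neq0$, the set $\{F<e^{2c}\}$ is unbounded, and only part of it is filled with gas. We call $D$ a \emph{fluid domain} if it is a nonempty bounded union of components of $\{F<e^{2c}\}$, symmetric in $z$, with $F>0$ on $\overline D$. We define $p,\rho$ by \eqref{euler} in $D$, and all matter terms are zero outside $D$.

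\subsection{The field equations}

Put $K=\frac12W^2e^{-4\nu}|\nabla\omega|^2$. The components of \eqref{EE} along the Killing orbits, together with the trace over the $(\vp,z)$-plane, are equivalent to (see \cite{BW,BGSM})
\begin{equation}\label{sys}
\begin{aligned}
\Delta_3\nu&=S_\nu:=-\nabla b\cdot\nabla\nu+K+4\pi e^{2\mu}\big(\rho+3p+2(\rho+p)\Gamma^2v^2\big),\\
\Delta_4b&=S_b:=-|\nabla b|^2+16\pi e^{2\mu}p,\\
\Delta_5\omega&=S_\omega:=-\nabla(3b-4\nu)\cdot\nabla\omega-16\pi e^{2\mu}(\rho+p)\Gamma^2\,\ob,\\
\Delta_2\zeta&=S_\zeta:=-|\nabla\nu|^2+\tfrac32K+8\pi e^{2\mu}\big(p+(\rho+p)\Gamma^2v^2\big).
\end{aligned}
\end{equation}
With $w=\vp+iz$ and $A=\frac14W^3e^{-4\nu}$, the two remaining equations read
\begin{equation}\label{Phi}
\Phi:=\tfrac12W_{ww}-W_w\zeta_w+W\nu_w^2-A\,\omega_w^2=0.
\end{equation}

The Bianchi identity relates \eqref{sys} and \eqref{Phi} as follows. Regard $\Pi=8\pi We^{2\zeta-2\nu}P(y)$ as a function of $(W,\zeta,\nu,\omega)$ through \eqref{euler}. Then \eqref{sys} says that the expressions
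\begin{align*}
E_1&=\Delta_2W-2\Pi,&E_2&=\Delta_2\zeta+|\nabla\nu|^2-A_W|\nabla\omega|^2-\Pi_W,\\
E_3&=2\dv_2(W\nabla\nu)+A_\nu|\nabla\omega|^2+\Pi_\nu,&E_4&=2\dv_2(A\nabla\omega)-\Pi_\omega
\end{align*}
vanish. We have $\Pi_\zeta=2\Pi$, and $4\del_{\bar w}(hf_w^2)=2f_w\dv_2(h\nabla f)-h_w|\nabla f|^2$ for any real $h,f$. For $C^2$ fields the chain rule therefore gives
\begin{equation}\label{bianchi}
4\del_{\bar w}\Phi=\tfrac12\del_wE_1-\zeta_wE_1-W_wE_2+\nu_wE_3-\omega_wE_4
\end{equation}
in distributions on $\RR^2$. No term arises on $\del D$, because $P(0)=P'(0)=0$.

\subsection{The Einstein--Euler equations as a fixed point problem}

Let $\|f\|_\delta=\sup(\jx^\delta|f|+\jx^{\delta+1}|\nabla f|)$. Let $\Xcal$ be the Banach space of all $Z=(\nu,b,\omega,\zeta,c)$, with $\nu,b,\omega\in C^1$ and $\zeta\in C^0$ even in $\vp$ and $z$, and with finite norm
\[
\|Z\|=\|\nu\|_{3/4}+\|b\|_{3/4}+\|\omega\|_{7/4}+\sup\jx^{-1}|\zeta|+|c|.
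\]

\begin{definition}
A \emph{star} consists of $(Z,\Omega)\in\Xcal\times\RR$ and a fluid domain $D$ such that the fields are $C^2$, the equations \eqref{sys} and \eqref{Phi} hold, $\zeta=b$ on the axis, and $\zeta\to0$ at infinity. The star is \emph{regular} if $D$ is connected, $0\in D$, and $\nabla F\neq0$ on $\del D$. It is \emph{critical} if $\nabla F$ vanishes at some point of $\del D$.
\end{definition}

A regular star satisfies \eqref{PV}. The acceleration of the gas is $\frac12d\log F$, so a critical star has a surface point that moves on a geodesic, and \eqref{PV} fails there. A static star of finite radius, written in isotropic coordinates, is a regular star $(Z_0,0)$ with $\omega=0$ and $\zeta=b$.

For $Z\in\Xcal$ and any fluid domain we have
\begin{equation}\label{src}
S_\nu,\,S_b,\,S_\zeta=O(\jx^{-7/2}),\qquad S_\omega=O(\jx^{-9/2}).
\end{equation}
Let $\Delta_n^{-1}$ be the Newtonian potential for $n\geq3$, and let
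\[
\Delta_2^{-1}S(x)=\frac1{2\pi}\int_{\RR^2}\log\frac{|x-x'|}{|x'|}\,S(x')\,dx'.
\]
Under \eqref{src}, the potentials of $S_\nu,S_b,S_\omega$ are $O(\jx^{-1})$, $O(\jx^{-3/2})$ and $O(\jx^{-5/2})$, with the corresponding scaled $C^{1,\lambda}$ bounds. The potential of $S_\zeta$ has gradient $O(\jx^{-1})$ and equals $k_1\log|x|+k_2+O(|x|^{-1})$ at infinity, for constants $k_1,k_2$. Hence these operators are compact from the weighted sup norms in \eqref{src} to the components of $\Xcal$.

\begin{proposition}\label{prop}
Let $D$ be a fluid domain for $(Z,\Omega)\in\Xcal\times\RR$. These data form a star if and only if
\begin{equation}\label{fix}
\nu=\Delta_3^{-1}S_\nu,\quad b=\Delta_4^{-1}S_b,\quad\omega=\Delta_5^{-1}S_\omega,\quad\zeta=b(0)+\Delta_2^{-1}S_\zeta.
\end{equation}
In that case \eqref{metric} is an asymptotically flat $C^2$ solution of \eqref{EE} on $\RR\times\RR^3$.
\end{proposition}

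\begin{proof}
A star satisfies \eqref{fix} by Liouville's theorem. Conversely, assume \eqref{fix}. The fields are $C^{1,\lambda}$, so the sources are $C^{0,\lambda}$ and the fields are $C^{2,\lambda}$. By \eqref{bianchi}, $\Phi$ is entire. Since $B$ is harmonic in $\RR^4$ outside a ball, we have $W_{ww}\to0$ at infinity. The other terms of $\Phi$ tend to zero by the bounds above. Thus $\Phi=0$.

On the axis $\operatorname{Im}\Phi=\frac14B\,\del_z(\zeta-b)$, and $\zeta(0)=b(0)$. So $\zeta=b$ on the axis. Letting $z\to\infty$ there gives $k_1=0$ and $b(0)+k_2=0$, whence $\zeta=O(|x|^{-1})$.

In Cartesian coordinates, the only coefficients of $\mathbf g$ that are not obviously $C^2$ have the form $q\,x_ix_j/\vp^2$ with $i,j\leq2$. Here $q=e^{2b-2\nu}-e^{2\mu}$ is $C^2$, even in $\vp$, and zero on the axis. Such functions are $C^2$ by Taylor's formula, and \eqref{EE} extends to the axis by continuity. Scaled Schauder estimates in the vacuum region show that $\mathbf g$ differs from the Minkowski metric by $O(|x|^{-1})$, each derivative gaining a factor $|x|^{-1}$.
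\end{proof}

Let $\Ocal$ be the set of $(Z,\Omega)$ for which $\{F<e^{2c}\}$ has a component $D$ that contains the origin, is a fluid domain, and has $\nabla F\neq0$ on $\del D$. For such a point, $\overline D$ has a bounded neighborhood $U$ with $F>e^{2c}$ on $\overline U\setminus\overline D$. For nearby $(Z,\Omega)$, the set $U\cap\{F<e^{2c}\}$ is a relatively compact domain isotopic to $D$, and the matter terms are $C^1$ functions of the fields, multiplied by $1_U$. So $\Ocal$ is open, and the sources are $C^1$ maps on $\Ocal$ in the norms of \eqref{src}.

Define $T:\Ocal\to\Xcal$ by taking the right-hand sides of \eqref{fix} as its first four components and
\[
c+\kappa-\max\nolimits_Dy
\]
as the fifth. This map is continuous and locally compact. \emph{Its fixed points are exactly the regular stars with $\max y=\kappa$.} We write $T_0$ for the $C^1$ map obtained by replacing $\max_Dy$ with $y(0)$.

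\section{The free boundary problem for rotating stars}\label{sec:3}

\subsection{Main result}

Let $g$ be the metric of the slices $t=\text{const}$. With a regular star we associate the two positive numbers
\[
\fa=\inf_{x\in D}\frac{y(x)}{\dist_g(x,\del D)},\qquad\fn=\inf_{\RR^3}N.
\]
The first is the best lower constant in \eqref{PV}. The second measures the strength of the field: $\fn^{-1}-1$ is the largest redshift factor between an observer of zero angular momentum and infinity, and $N$ would vanish on a horizon.

\begin{theorem}[Existence and global continuation]\label{main}
Let $P$ satisfy \eqref{EOS}, and let $\kappa>0$ be any value for which the static star $(Z_0,0)$ has finite radius. Let $\Scal\subset\Xcal\times[0,\infty)$ be the set of regular stars with $\max y=\kappa$, and let $\Ccal$ be its connected component containing $(Z_0,0)$.
\begin{enumerate}
\item[(i)] Near $(Z_0,0)$, the set $\Scal$ is a $C^1$ curve $\{(Z(\Omega),\Omega):0\leq\Omega<\Omega_0\}$ with $\Omega_0>0$.
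\item[(ii)] Every star in $\Ccal$ other than $(Z_0,0)$ has $0<\omega<\Omega$, and its fluid region is homeomorphic to a ball.
\item[(iii)] Either $\inf_\Ccal\fa=0$ or $\inf_\Ccal\fn=0$.
\item[(iv)] If $\inf_\Ccal\fn>0$ and $\sup_\Ccal\diam D<\infty$, then a sequence in $\Ccal$ converges in $\Xcal\times\RR$ to a critical star.
\end{enumerate}
\end{theorem}

For the laws \eqref{poly} with $4/3<\gamma<2$, the theorem applies at every central pressure. This includes the star of maximal mass and the unstable stars beyond it. The proof rests on three lemmas.

\begin{lemma}[Nondegeneracy]\label{L1}
The operator $I-D_ZT_0(Z_0,0)$ is an isomorphism of $\Xcal$.
\end{lemma}

\begin{lemma}[The lapse controls the metric]\label{L2}
Every star with $N\geq\eps>0$ satisfies
\[
|\nu|+|b|+|\zeta|\leq C,\qquad\sup_{x_0}\int_{\RR^3}\frac{\rho+|\nabla\nu|^2+K}{|x-x_0|}\,dx\leq C,
\]
where $C$ depends only on $\eps$.
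\end{lemma}

\begin{lemma}[Size and compactness]\label{L3}
Consider the stars in $\Scal$ with $\fn\geq\eps>0$.
\begin{enumerate}
\item[(a)] If also $\fa\geq\eps$, then $\diam D\leq C(\eps,\kappa,P)$.
\item[(b)] Every sequence with bounded diameters has a subsequence that converges in $\Xcal\times\RR$ to a star with $\max y=\kappa$. The limit is regular or critical, and it is regular if $\fa\geq\eps$ along the sequence.
\end{enumerate}
\end{lemma}

Lemma~\ref{L1} expresses the rigidity of static stars under static perturbations, which goes back to \cite{KS}. We give a direct proof in the present gauge. It uses a first-order system of a kind familiar from the perturbation theory of gravitational instantons \cite{GMST}.

Lemma~\ref{L2} is the main new estimate. The lapse equation has the coefficient $B$, for which no lower bound is known in advance. We show that $B$ is nevertheless a doubling weight with a Poincar\'e inequality. The resulting Green function bound turns out to be exactly what is needed to bound $B$ from below. Lemma~\ref{L3}(a) then holds because a long star with a nondegenerate surface would have a large potential.

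\subsection{Harnack inequalities and Green functions}

For uniformly elliptic operators in divergence form with bounded coefficients, we use the local maximum principle, the weak and strong Harnack inequalities, and the H\"older estimates of \cite[Chapter 8]{GT}. Without lower order terms, the Green function of such an operator on $\RR^n$, $n\geq3$, is comparable to $|x-x'|^{2-n}$ \cite{LSW}. As a standard consequence, a bounded solution obeys an interior H\"older estimate if its right-hand side $S$ satisfies the Morrey bound $\avg_{Q(x,r)}|S|\leq Cr^{\delta-2}$ for some $\delta>0$.

If $f\geq0$ is subharmonic, then for every $\delta>0$ \cite[Theorem 9.20]{GT}
\begin{equation}\label{mean}
\sup_{Q(x,r)}f\leq C_\delta\Big(\avg_{Q(x,2r)}f^\delta\Big)^{1/\delta}.
\end{equation}

We also need the following consequence of the heat kernel bounds of Grigor'yan and Saloff-Coste \cite{Gr}, \cite[Chapter 5]{SC}.

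\begin{lemma}\label{green}
Let $B$ be a positive $C^2$ weight on $\RR^3$ tending to $1$ at infinity, and let $\operatorname{Vol}(x,r)=\int_{Q(x,r)}B$. Suppose that, for all $x$, $r$ and $f\in C^1$,
\[
\operatorname{Vol}(x,2r)\leq C_0\operatorname{Vol}(x,r),\qquad
\inf_{k\in\RR}\int_{Q(x,r)}|f-k|^2B\leq C_0r^2\int_{Q(x,10r)}|\nabla f|^2B.
\]
Then the Green function of $-\dv_3(B\nabla\,\cdot\,)$ is comparable to $\int_{|x-x'|}^\infty r\,dr/\operatorname{Vol}(x,r)$, with constants depending only on $C_0$.
\end{lemma}

Finally, we record the divergence forms of \eqref{sys}. Put $\Lcal=\dv_3(B\nabla\,\cdot\,)$ and
\[
V=16\pi e^{2\mu}p,\qquad\Sigma=|\nabla\nu|^2+K+4\pi e^{2\mu}\big(\rho+3p+2(\rho+p)\Gamma^2v^2\big).
\]
Every star satisfies
\begin{gather}
\Lcal\nu=B(\Sigma-|\nabla\nu|^2)\geq\tfrac34VB,\qquad\Lcal N=BN\Sigma,\qquad\Delta_4B=VB,\label{div1}\\
\dv_5(B^3N^{-4}\nabla\ob)=16\pi B^3N^{-4}e^{2\mu}(\rho+p)\Gamma^2\,\ob.\label{div2}
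\end{gather}
By the maximum principle,
\begin{equation}\label{signs}
N\leq1,\qquad B\leq1,\qquad0<\omega<\Omega\ \text{ if }\Omega>0,\qquad\omega=0\ \text{ if }\Omega=0.
\end{equation}

\subsection{Proof of Lemma \ref{L1}}

Since $D_ZT_0$ is compact, it suffices to prove injectivity. Let $(\dot\nu,\dot b,\dot\omega,\dot\zeta,\dot c)$ be in the kernel. These functions are $C^{2,\lambda}$ and solve the linearization of \eqref{sys}, with $\dot c=\dot\nu(0)$ and $\dot\zeta(0)=\dot b(0)$.

\smallskip
\noindent\textbf{Step 1 - reduction to the static equations.}
The function $\dot\omega$ solves \eqref{div2} and decays, so $\dot\omega=0$. Linearizing \eqref{bianchi} shows that $\dot\Phi$ is entire. As in Proposition~\ref{prop}, it follows that $\dot\Phi=0$, that $q:=\dot\zeta-\dot b$ vanishes on the axis, and that $\dot\zeta\to0$ at infinity. We thus have a $C^2$ solution of the linearized static Einstein equations. In terms of $\widehat g=N^2g=e^{2\zeta}(d\vp^2+dz^2)+W^2d\varphi^2$, the static equations are
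\begin{equation}\label{static}
\Ric(\widehat g)=2\,d\nu\otimes d\nu-2\Psi\,\widehat g,\qquad2\Delta_{\widehat g}\nu=-\Psi_\nu,\qquad\Psi=8\pi e^{-2\nu}P(c-\nu).
\end{equation}

Let $s=\log|x|$, let a prime denote $\del_s$, and let $\sigma=d\theta^2+\sin^2\theta\,d\varphi^2$. The background is $\widehat g=f^2(ds^2+\sigma)$ with $f=e^sB$. Put $H=f'/f$. Then
\begin{equation}\label{bg}
f^2\Psi_\nu=-2(\nu''+H\nu').
\end{equation}
By \eqref{TOV}, $\nu'$ is positive. It is comparable to $e^{2s}$ as $s\to-\infty$ and to $e^{-s}$ as $s\to\infty$.

\smallskip
\noindent\textbf{Step 2 - a change of gauge.}
Define $X=\xi\,\del_s+\eta\,\del_\theta$ by
\[
\eta=\sin\theta\int_{\pi/2}^\theta\frac{q}{\sin\theta}\,d\theta,\qquad\xi_\theta=-\eta',\qquad\int_{S^2}\xi=0.
\]
Since $q,q',q''$ are H\"older continuous and vanish at the poles, $X$ is a $C^1$ vector field on $\RR\times S^2$. The $C^{1,\lambda}$ norm of $q$ on $[s,s+1]\times S^2$ is $O(e^s)$ as $s\to-\infty$ and $o(1)$ as $s\to\infty$. The same bounds hold for $\eta,\eta_\theta,\xi$ in the sup norm.

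Subtract the Lie derivative along $X$ of the background. This gives another solution of the linearized equations, in the sense of distributions. Because $\eta_\theta-\eta\cot\theta=q$, its metric part is $2f^2(\alpha\,ds^2+\beta\,\sigma)$. Calling its lapse part $\phi$, we have
\begin{equation}\label{RW}
\alpha=\dot\zeta-H\xi-\xi',\qquad\beta=\dot\zeta-H\xi-\eta_\theta,\qquad\phi=\dot\nu-\nu'\xi.
\end{equation}
We expand these functions in spherical harmonics. Only even degrees $\ell$ occur, by the symmetry in $z$.

\smallskip
\noindent\textbf{Step 3 - the degrees $\ell\geq2$.}
In a metric $e^{2a_1}ds^2+e^{2a_2}\sigma$ the spheres are umbilic. The trace-free tangential part of \eqref{static}, the Codazzi equation and the Gauss equation read
\begin{gather*}
\big(e^{-a_1}\operatorname{Hess}e^{a_1}+2\,d\nu\otimes d\nu\big)^{\text{trace-free}}=0,\qquad
d(e^{-a_1}a_2')+2e^{-a_1}\nu'\,d\nu=0,\\
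e^{-2a_1}\big((a_2')^2-(\nu')^2\big)-e^{-2a_2}\big(1-\Delta_\sigma a_2-|d\nu|_\sigma^2\big)=\Psi,
\end{gather*}
where $d$ and $\operatorname{Hess}$ are taken on the spheres. Linearize, and let $\alpha,\beta,\phi$ denote in this step the coefficients of a harmonic of degree $\ell\geq2$. With $\Lambda=\ell(\ell+1)-2>0$ we obtain
\[
\alpha=0,\qquad\beta'=-2\nu'\phi,\qquad2H\beta'-2\nu'\phi'-\Lambda\beta=f^2\Psi_\nu\,\phi.
\]
By \eqref{bg}, the last equation becomes $(f\phi/\nu')'=-\Lambda f\beta/(2\nu'^2)$. Hence
\begin{equation}\label{mono}
\Big(\frac{f\beta\phi}{\nu'}\Big)'=-2f\phi^2-\frac{\Lambda f}{2\nu'^2}\,\beta^2.
\end{equation}
As $s\to-\infty$ we have $\beta,\phi=O(e^s)$. As $s\to\infty$ we have $\phi=O(e^{-3s/4})$ and $\beta\to0$, so $\beta=O(e^{-7s/4})$ by the equation for $\beta'$. Thus $f\beta\phi/\nu'$ tends to zero at both ends, and \eqref{mono} gives $\beta=\phi=0$.

\smallskip
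\noindent\textbf{Step 4 - the degree zero.}
The functions \eqref{RW} now depend on $s$ only. They equal the spherical means of $\dot\zeta$, $\frac12(\dot\zeta+\dot b)$ and $\dot\nu$. The area radius of $g$ is $R=fe^{-\nu}$, and $H-\nu'=(1-2m/R)^{1/2}$ is bounded below. Add to $\xi$ the function $(\beta-\phi)/(H-\nu')$, which is bounded together with its derivative.

In the new gauge $R$ is unperturbed. The perturbations $\dot m$ and $\dot y=\dot c-\phi$ solve the linearization of \eqref{TOV}. As $R\to0$ we have $\dot m=O(R)$ and $\dot y\to\dot c-\dot\nu(0)=0$. On bounded intervals the first equation gives $|\dot m|\leq CR^3\sup_{(0,R]}|\dot y|$, and then the second gives $|d\dot y/dR|\leq CR\sup_{(0,R]}|\dot y|$. So $\dot y=\dot m=0$. Since $\phi\to0$ at infinity, we get $\dot c=0$, and then $\alpha=\beta=\phi=0$.

By \eqref{RW} we now have $\xi'=\eta_\theta$, in addition to $\xi_\theta=-\eta'$. So $\eta$ is harmonic in the strip $0<\theta<\pi$. It vanishes on the edges and tends to zero at the ends. Hence $\eta=0$, $q=0$, and $\xi$ is constant. As $s\to\infty$ we have $\dot\zeta=H\xi\to0$ and $H\to1$. Therefore $\xi=0$ and $\dot\zeta=\dot b=\dot\nu=0$. \qed

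\subsection{Proof of Lemma \ref{L2}}

Constants in this proof depend only on $\eps$. By \eqref{signs} we have $\eps\leq N\leq1$ and $B\leq1$.

\smallskip
\noindent\textbf{Step 1 - a one-sided Harnack inequality for $B$.}
In the half-plane $\vp>0$, \eqref{div1} gives $\Delta_2W=VW\geq0$ and
\[
\dv_2\big(N^{4/3}\nabla(N^{-4/3}W)\big)=\Delta_2W-\tfrac43\dv_2(W\nabla\nu)\leq0.
\]
Thus $W$ is subharmonic, and it is comparable to a positive supersolution of a uniformly elliptic equation. On a disc whose radius is a small fixed fraction of its distance to the axis, the mean value inequality and the weak Harnack inequality give $\sup W\leq C\inf W$. The same then holds for $B$.

Let $x^*$ be a point with $\vp^*=\vp(x^*)>0$. Chaining such discs, we obtain
\[
B(x)\leq C\big(\vp^*/\vp(x)\big)^{C_1}B(x^*)\qquad\text{for }|x-x^*|\leq40\vp^*.
\]
Now $B$ is subharmonic on all of $\RR^4$, where $1/\vp$ is locally integrable. So \eqref{mean} with $\delta=1/C_1$ removes the singular factor:
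\begin{equation}\label{carleson}
B(x)\leq CB(x^*)\qquad\text{whenever }|x-x^*|\leq20\,\vp(x^*).
\end{equation}
This also holds for points of $\RR^3$, since the projection to the half-plane does not increase distances.

\smallskip
\noindent\textbf{Step 2 - the Green function of $\Lcal$.}
We work in $\RR^3$ and put $\overline B(x,r)=\sup_{Q(x,r)}B$. Every ball $Q(x,r)$ contains a ball of radius $r/4$ on which $\vp\geq r/2$. Hence \eqref{carleson} gives
\[
r^3\,\overline B(x,2r)\leq C\operatorname{Vol}(x,r)\leq Cr^3\,\overline B(x,r),
\]
which implies the doubling condition.

We next prove the Poincar\'e inequality on $Q(x_0,r)$. If $\vp(x_0)\geq2r$, then $B$ is comparable to a constant on this ball and the Euclidean inequality applies. Otherwise, for $x\in Q(x_0,r)$ off the axis, consider the cone pointing away from the axis,
\[
Y_x=\{x+te:\ 0<t<2r,\ |e|=1,\ e\cdot\nabla\vp(x)>1/2\}.
\]
Every $x'\in Y_x$ has $\vp(x')\geq|x-x'|/2$. The part of $Y_x$ with $t>r$ lies in the connected shell
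\[
Y=\{r/2<\vp<5r,\ |z-z_0|<3r\}\subset Q(x_0,10r).
\]
Integration along the rays of the cone and the Euclidean Poincar\'e inequality on $Y$ give
\[
\big|f(x)-\avg_Yf\big|\leq C\int_{Y_x}\frac{|\nabla f(x')|}{|x-x'|^2}\,dx'+Cr\avg_Y|\nabla f|.
\]
By \eqref{carleson}, $B(x)\leq CB(x')$ for all $x'\in Y_x\cup Y$. We may therefore multiply by $B(x)^{1/2}$ and move this factor inside the integrals. Young's inequality then yields the weighted Poincar\'e inequality.

By Lemma~\ref{green}, the Green function of $-\Lcal$ with pole $x_0$ is at least $1/\big(C|x-x_0|\,\overline B(x_0,|x-x_0|)\big)$. The function $1-N$ lies in $[0,1]$ and satisfies $-\Lcal(1-N)=BN\Sigma$, so it dominates the Green potential of $BN\Sigma$. We conclude that
\begin{equation}\label{pot}
\int_{\RR^3}\frac{B\,\Sigma}{|x-x_0|\,\overline B(x_0,|x-x_0|)}\,dx\leq C\qquad\text{for all }x_0.
\end{equation}

\smallskip
\noindent\textbf{Step 3 - the lower bound for $B$.}
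Let $x_0$ lie on the axis, and let $M(r)$ be the mean of $B$ over the sphere of radius $r$ about $x_0$ in $\RR^4$. It increases from $B(x_0)$ to $1$, and $\overline B(x_0,r)\leq CM(r)$ by \eqref{carleson}. On axisymmetric functions the measure of $\RR^4$ is $2\vp$ times that of $\RR^3$. Since $\Delta_4B=VB$ and $V\leq\frac43\Sigma$, we get
\[
M'(r)\leq\frac C{r^2}\int_{Q(x_0,r)\subset\RR^3}B\,\Sigma\,dx.
\]
By Fubini's theorem, the monotonicity of $M$, and \eqref{pot},
\[
-\log B(x_0)=\int_0^\infty\frac{M'}{M}\,dr\leq C\int_{\RR^3}\frac{B\,\Sigma}{|x-x_0|\,M(|x-x_0|)}\,dx\leq C.
\]
So $B\geq1/C$ on the axis. By \eqref{carleson} the same holds everywhere. Now \eqref{pot} becomes
\begin{equation}\label{pot2}
\sup_{x_0}\int_{\RR^3}\frac{\Sigma}{|x-x_0|}\,dx\leq C.
\end{equation}

\smallskip
\noindent\textbf{Step 4 - the conformal factor.}
In the half-plane we have $|\Delta_2\zeta|\leq2\Sigma$. Moreover $\zeta=b$ is bounded on the axis, and $\zeta\to0$ at infinity. Put $d^2=(\vp-\vp_0)^2+(z-z_0)^2$. The Dirichlet Green function of the half-plane satisfies
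\[
\frac1{4\pi}\log\Big(1+\frac{4\vp\vp_0}{d^2}\Big)\leq C\int_0^{2\pi}\frac{\vp\,d\varphi}{\big(d^2+4\vp\vp_0\sin^2(\varphi/2)\big)^{1/2}}.
\]
Indeed, if $\vp_0\leq4\vp$, the integral is at least $\frac12\operatorname{arsinh}(\sqrt{\vp\vp_0}/d)$. If $\vp_0>4\vp$, then $d\geq\frac34\vp_0$, the left-hand side is at most $C\vp/d$, and the integral is at least $\vp/d$.

The denominator in the integral is the distance $|x-x_0|$ in $\RR^3$. Green's formula and \eqref{pot2} therefore give $|\zeta|\leq C$. Then $\mu$ is bounded, so $\rho\leq C\Sigma$, and \eqref{pot2} gives the remaining assertion. \qed

\subsection{Proof of Lemma \ref{L3}}

Constants now depend on $\eps,\kappa,P$. By Lemma~\ref{L2}, $g$ is uniformly equivalent to the Euclidean metric. At a point where $\del D$ meets the axis we have $c=\nu$, so $\log\eps\leq c\leq0$. By \eqref{euler}, $\Gamma\leq e^\kappa/\eps$ in $D$.

It follows that $V$ is bounded, so $B$ is bounded in $C^{1,1/2}$ on unit balls. It also follows that \eqref{div2} is uniformly elliptic with bounded coefficients, so $\ob\geq0$ satisfies Harnack's inequality on balls of fixed radius. Finally, $v<1$ gives
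\begin{equation}\label{vbound}
\vp\,\ob\leq C\qquad\text{on }\overline D.
\end{equation}

\smallskip
\noindent\textbf{Step 1 - the angular velocity near the axis.}
We claim that for each $\delta>0$ there is $L$ such that, for $x_0\in\overline D$,
\begin{equation}\label{needle}
\ob(x_0)\geq L\quad\Longrightarrow\quad y(x_0)\leq\delta\ \text{ and }\ \min_{\del D}|\nabla y|\leq\delta.
\end{equation}
A rigid flow has no expansion or shear, and its acceleration is $-dy$. The Raychaudhuri equation therefore gives $\Box_{\mathbf g}y\geq-4\pi(\rho+3p)$ in $D$, the difference being the square of the vorticity. Since $\Box_{\mathbf g}y=e^{-2\mu}B^{-1}\Lcal y$, the function $\widetilde y=y1_D$ satisfies
\[
0\leq\widetilde y\leq\kappa,\qquad-\Lcal\widetilde y\leq C1_D\quad\text{weakly in }\RR^3.
\]

Suppose that $\ob(x_0)\geq L$, and let $o(1)$ denote quantities that tend to zero uniformly as $L\to\infty$. By Harnack's inequality and \eqref{vbound}, the set $\overline D\cap Q(x_0,4)$ lies in the tube $\{\vp\leq C/L\}$. So $\|1_D\|_{L^4(Q(x_0,4))}=o(1)$, and the local maximum principle gives $\sup_{Q(x_0,3)}\widetilde y=o(1)$.

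Let $e$ be a horizontal unit vector pointing away from the axis at $x_0$. The closed ball of radius $\frac12$ about $x_0+te$ misses $\overline D$ when $t=1$. Decrease $t$ until the ball first touches $\overline D$, at a point $x_1$. In the concentric shell with radii $\frac12$ and $1$, solve $-\Lcal h=C1_D$, with $h=0$ on the inner sphere and $h=\sup_{Q(x_0,3)}\widetilde y$ on the outer one. Then $\widetilde y\leq h$, and the $W^{2,4}$ estimate gives $\|h\|_{C^1}=o(1)$. The surface $\del D$ is tangent to the inner sphere at $x_1$, so $|\nabla y(x_1)|\leq|\nabla h(x_1)|=o(1)$. This proves \eqref{needle}.

\smallskip
\noindent\textbf{Step 2 - local regularity.}
Let $x_0\in\RR^3$ and $\psi=(1+\vp(x_0))\,\ob$. We claim that a bound on $\psi(x_0)$ gives bounds for $\nu$, $\psi$ and $F$ in $C^{1,1/2}(Q(x_0,1))$.

By Harnack's inequality, $\psi$ is bounded on $Q(x_0,10)$. The H\"older estimate and Caccioppoli's inequality for \eqref{div2} give $\avg_{Q(x,r)}|\nabla\psi|^2\leq Cr^{\delta-2}$ for some $\delta>0$, on small balls of $\RR^5$ inside $Q(x_0,9)$. In this region $K\leq C\min(1,\vp^2)|\nabla\psi|^2$. It follows that
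\[
\avg_{Q(x,r)}K\leq Cr^{\delta-2}\qquad\text{on small balls of $\RR^3$ inside }Q(x_0,8).
\]
Indeed, if $\vp(x)\geq4r$, a mean over the ball in $\RR^3$ is bounded by a multiple of the mean over the ball of twice the radius in $\RR^5$. If $\vp(x)<4r$, we pass to a ball of radius $5r$ centered on the axis, and use that $\vp^2\,dx$ on $\RR^3$ is a constant multiple of the measure of $\RR^5$.

Since $\Lcal\nu=BK+O(1)$, the function $\nu$ is uniformly H\"older continuous. The leading coefficient of \eqref{div2} is then H\"older continuous, so $\nabla\psi$ is bounded \cite[Theorem 8.32]{GT}. Hence $K$ is bounded. The $W^{2,6}$ estimates, first for $\nu$ in $\RR^3$ and then with exponent $10$ for $\psi$ in $\RR^5$, prove the claim for these two functions. The claim for $F=N^2-\vp^2B^2N^{-2}\ob^2$ follows.

\smallskip
\noindent\textbf{Step 3 - the diameter.}
Suppose that $\fa\geq\eps$. Then $|\nabla y|\geq1/C$ on $\del D$, so \eqref{needle} and \eqref{vbound} give $(1+\vp)\ob\leq C$ on $\overline D$. By Step 2, every unit ball centered on $\del D$ contains a ball of radius $1/C$ that lies in $D$ and on which $y\geq1/C$. The integral of $\rho$ over such a unit ball is thus at least $1/C$.

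As $\overline D$ is connected, the boundary of the unbounded component of its complement is connected. This boundary has the same diameter as $D$. Let $x_0$ be an endpoint of a diameter. Then $\del D$ has a point at distance $2j$ from $x_0$ for each integer $1\leq j\leq\frac12\diam D$. Lemma~\ref{L2} gives
\[
\sum_{1\leq j\leq\frac12\diam D}\frac1j\leq C\int_{\RR^3}\frac{\rho}{|x-x_0|}\,dx\leq C,
\]
which proves (a).

\smallskip
\noindent\textbf{Step 4 - compactness.}
We now assume only that the diameters are bounded, and we let the constants depend on this bound. At a point where $y=\kappa$, \eqref{needle} gives $\ob\leq C$. By Harnack's inequality, $\ob\leq C$ on $D$. The right-hand side of \eqref{div2} is therefore bounded and supported in a fixed ball. The Green function bound in $\RR^5$ yields $0\leq\omega\leq C\jx^{-3}$. In particular $\Omega=\ob+\omega\leq C$, and Step 2 applies on bounded sets.

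Outside a fixed ball $B$ is harmonic in $\RR^4$, so $\|b\|_2\leq C$. For large $|x_0|$ put $r=|x_0|/20$. The vacuum equations are invariant under the scaling
\[
(\nu,b,\omega)\mapsto\big(\nu(r\,\cdot),\,b(r\,\cdot),\,r\,\omega(r\,\cdot)\big).
\]
So the argument of Step 2 applies to the bounded function $\psi=r\,\omega(r\,\cdot)$. The equation for $\psi$ is linear and homogeneous, and we obtain $\|\omega\|_3\leq C$. Then $|\Lcal\nu|\leq C\jx^{-6}$, which gives $\|\nu\|_1\leq C$. Thus \eqref{src} holds uniformly. By \eqref{fix}, a subsequence $(Z_j,\Omega_j)$ converges in $\Xcal\times\RR$ to some $(Z,\Omega)$.

The functions $\widetilde y_j$ are uniformly Lipschitz, so we may assume that they converge uniformly to some $\widetilde y$ with $\max\widetilde y=\kappa$. On $D=\{\widetilde y>0\}$ we have $\widetilde y=c-\frac12\log F$. Hence $D$ is a fluid domain for $(Z,\Omega)$. The equations \eqref{fix} pass to the limit, so the limit is a star.

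Suppose that it is not critical, and let $D'$ be a component of $D$. There is a neighborhood $U$ of $\overline{D'}$ with $F>e^{2c}$ on $\overline U\setminus\overline{D'}$. For large $j$, the set $U\cap\{F_j<e^{2c_j}\}$ is connected and relatively compact in $U$. It meets $D_j$, so it equals $D_j$. Therefore $D=D'$ and $0\in\overline D$. By symmetry $\nabla F(0)=0$, so $0\notin\del D$. The limit is thus regular.

Finally, suppose that $\fa\geq\eps$ along the sequence. Then points of $D_j$ where $y_j$ is small are close to $\del D_j$. So every point of $\del D$ is a limit of points of $\del D_j$, at which $|\nabla F_j|\geq1/C$. Hence the limit is not critical. \qed

\subsection{Proof of Theorem \ref{main}}

\textbf{Step 1 - the local curve.}
By Lemma~\ref{L1} and the implicit function theorem, the fixed points of $T_0$ near $(Z_0,0)$ form a $C^1$ curve $Z(\Omega)$. Schauder estimates show that the fields converge in $C^2_{\rm loc}$ as $\Omega\to0$. The static function $y$ has a unique, nondegenerate maximum at the origin, and $\nabla y(0)=0$ always holds by symmetry. So $\max y=y(0)$ along the curve for small $\Omega$, and $Z(\Omega)$ is a fixed point of $T$.

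Let $y_1,y_2$ correspond to two points near $(Z_0,0)$. Their maxima over the fluid domains are attained at points $x_1,x_2$ near the origin, and
\[
(y_1-y_2)(x_2)\leq\max y_1-\max y_2\leq(y_1-y_2)(x_1).
\]
Hence the Lipschitz constant of $T-T_0$ tends to zero on shrinking neighborhoods of $(Z_0,0)$. With Lemma~\ref{L1} this gives
\begin{equation}\label{stab}
\|Z-Z(\Omega)\|\leq C\|Z-T(Z,\Omega)\|\qquad\text{near }(Z_0,0),
\end{equation}
which proves (i). It also shows that $T(\cdot,0)$ has the derivative $D_ZT_0(Z_0,0)$ at $Z_0$. So $Z_0$ is a fixed point of Leray--Schauder index $\pm1$.

\smallskip
\noindent\textbf{Step 2 - the static member is unique.}
We use the theorem of Masood-ul-Alam \cite{MuA}: \emph{a static, asymptotically flat stellar model, whose density is a positive, nondecreasing, piecewise $C^1$ function of the pressure for $p>0$, is spherically symmetric.}

By \eqref{signs}, a star in $\Scal$ with $\Omega=0$ is static. It is therefore isometric to the solution of \eqref{TOV} with central value $\kappa$. After a rotation, the isometry preserves the orbits of $\del_\varphi$. It then induces a conformal map of the half-plane that fixes infinity, that is, a similarity. The normalization at infinity excludes dilations, and the symmetry in $z$ excludes translations. So the star is $(Z_0,0)$.

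Part (ii) now follows from \eqref{signs} and from the fact that the isotopy class of $D$ is locally constant on $\Ocal$.

\smallskip
\noindent\textbf{Step 3 - continuation.}
We show that $\Ccal$ is not compact, by the usual degree argument \cite{Ra}. The set $\Scal$ is locally compact. If $\Ccal$ were compact, it would lie in a compact, relatively open subset $\Scal'$ of $\Scal$. Choose a bounded neighborhood $\mathcal U$ of $\Scal'$ in $\Xcal\times[0,\infty)$ such that $\overline{\mathcal U}\subset\Ocal$, $\overline{\mathcal U}\cap\Scal=\Scal'$, and $T$ is compact on $\overline{\mathcal U}$. The degree of $I-T(\cdot,\Omega)$ on the slices of $\mathcal U$ does not depend on $\Omega$. It is $\pm1$ for $\Omega=0$ by Steps 1 and 2, and it is $0$ for large $\Omega$. This is a contradiction.

Suppose that $\inf_\Ccal\fn>0$ and that the diameters are bounded. By Lemma~\ref{L3}(b), $\Ccal$ is relatively compact, so it has a limit point outside $\Ccal$. This limit cannot be regular, because $\Ccal$ is closed in $\Scal$. It is therefore critical, which proves (iv).

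If both infima in (iii) were positive, Lemma~\ref{L3}(a) would bound the diameters, and Lemma~\ref{L3}(b) would make every limit point regular. Then $\Ccal$ would be compact. This proves (iii). \qed

\section{Concluding observations}\label{sec:4}

\subsection{Families that reach a critical star}

The situation of Theorem~\ref{main}(iv) does occur, with arbitrarily strong fields. As in the classical Roche model, we surround a given star with a light and extended atmosphere.

\begin{theorem}\label{roche}
Let $P$ and $\kappa$ be as in Theorem~\ref{main}. There is $y_*>0$ such that, for all small $\delta>0$, that theorem applies to the equation of state
\[
P_\delta(y)=P(y-y_*)+\delta P(y)
\]
with the value $\kappa+y_*$, and the corresponding family has a critical star with $\Omega>0$ as a limit point.
\end{theorem}

\begin{proof}
Clearly $P_\delta$ satisfies \eqref{EOS}. We keep the notation $Z_0$, $c_0$, $T$, $Z(\Omega)$ for the objects attached to $(P,\kappa)$. We work in a small neighborhood of $(Z_0,0)$ in which \eqref{stab} holds and $c\leq c_0/2$. There, the definition of the norm of $\Xcal$ gives
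\[
\vp\,\del_\vp F=-2(1-F)+O(\jx^{-3/4})\qquad\text{where }F>0.
\]
So for each $\tau>0$ there is $r_\tau$ such that $\del_\vp F<0$ wherever $0<F\leq e^{-2\tau}$ and $|x|\geq r_\tau$. If $c'\leq-\tau$, every bounded component of $\{F<e^{2c'}\}$ on whose closure $F>0$ therefore lies in $Q(0,r_\tau)$, since otherwise it would contain a horizontal ray. We shrink the neighborhood so that $\{F<e^{2c}\}\cap Q(0,r_{|c_0|/2})$ is exactly the domain $D$ used to define $T$.

Along the curve $Z(\Omega)$ we have $c=c_0+O(\Omega)$. For some $k>0$ we also have $\nu\leq-k/\jx$, by \eqref{div1} and the Green function bound, and $\ob\geq k\Omega$, by $\|\omega\|_{7/4}\leq C\Omega$ and Harnack's inequality. Hence, with smaller constants $k',k''>0$,
\[
F\leq1-k'\big(\jx^{-1}+\Omega^2\vp^2\big)\leq1-k''\Omega^{2/3}\qquad\text{on the plane }z=0.
\]
Fix a small $\Omega_1>0$, and put $\tau=\Omega_1^{5/6}$ and $y_*=-c_0-2\tau>0$. If $\eps_1>0$ is small enough, the tube
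\[
\mathcal T=\{(Z,\Omega):\ 0\leq\Omega\leq\Omega_1,\ \|Z-Z(\Omega)\|\leq\eps_1\}
\]
has the following properties:
\begin{enumerate}
\item $-3\tau<c+y_*<-\tau$ throughout $\mathcal T$;
\item if $\Omega=\Omega_1$, then $F<e^{-6\tau}$ on $\{z=0,\ \vp\leq r_\tau\}$;
\item if $\Omega=0$, then $\nabla F\neq0$ on $\{F=e^{2(c+y_*)},\ |x|\leq r_\tau\}$.
\end{enumerate}

Consider a regular star for $P_\delta$ with $\max y=\kappa+y_*$. Write its constant in \eqref{euler} as $c+y_*$, and suppose that $Z=(\nu,b,\omega,\zeta,c)$ satisfies $(Z,\Omega)\in\mathcal T$. By (1), its fluid region lies in $Q(0,r_\tau)$. By (2), this forces $\Omega<\Omega_1$. The part of the fluid region where $y>y_*$ is $D$. So the sources of this star differ from those defining $T(Z,\Omega)$ by terms of size $O(\delta)$ supported in $Q(0,r_\tau)$. For small $\delta$, \eqref{stab} gives
\[
\|Z-Z(\Omega)\|\leq C\delta<\eps_1.
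\]

Since $y_*<-c_0$, continuous dependence in \eqref{TOV} shows that the static star for $(P_\delta,\kappa+y_*)$ has finite radius and lies in $\mathcal T$ when $\delta$ is small. We have just shown that the connected family containing it cannot leave $\mathcal T$. On this family the lapse is therefore bounded below and the diameters are bounded. Theorem~\ref{main}(iv) provides a critical limit, and (3) shows that it has $\Omega>0$.
\end{proof}

\subsection{The slow rotation limit}

Differentiating \eqref{fix} along the curve of Theorem~\ref{main}(i) and using Lemma~\ref{L1}, we find $Z'(0)=(0,0,\omega_1,0,0)$. Here $1-\omega_1$ is the solution of \eqref{div2} on the static background that tends to $1$ at infinity. This is Hartle's equation for the dragging of inertial frames \cite{Ha}. His first-order solution is thus tangent to a family of exact solutions, for every static star covered by Theorem~\ref{main}.

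\subsection{Final remark}

For a prescribed law such as \eqref{poly}, Theorem~\ref{main} does not decide which alternative in (iii) occurs. Nor does it locate the point at which \eqref{PV} degenerates. Numerical work \cite{FS,MAKNP} indicates that families issuing from static stars end by shedding mass at the equator. A proof of this would require information on the shape of the star that our estimates do not provide.

\begin{thebibliography}{99}

\bibitem{ABS} L. Andersson, R. Beig, and B.G. Schmidt, Rotating elastic bodies in Einstein gravity, Comm. Pure Appl. Math. 63 (2010), 559--589.

\bibitem{AKR} H. Andr\'easson, M. Kunze, and G. Rein, Rotating, stationary, axially symmetric spacetimes with collisionless matter, Comm. Math. Phys. 329 (2014), 787--808.

\bibitem{AB} J.F.G. Auchmuty and R. Beals, Variational solutions of some nonlinear free boundary problems, Arch. Rational Mech. Anal. 43 (1971), 255--271.

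\bibitem{BW} J.M. Bardeen and R.V. Wagoner, Relativistic disks. I. Uniform rotation, Astrophys. J. 167 (1971), 359--423.

\bibitem{BGSM} S. Bonazzola, E. Gourgoulhon, M. Salgado, and J.-A. Marck, Axisymmetric rotating relativistic bodies: a new numerical approach for ``exact'' solutions, Astron. Astrophys. 278 (1993), 421--443.

\bibitem{CS} D. Coutand and S. Shkoller, Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum, Arch. Ration. Mech. Anal. 206 (2012), 515--616.

\bibitem{DHL} M.M. Disconzi, Z. Hu, and C. Luo, On a class of global solutions to 3D free-boundary relativistic Euler equations with a physical vacuum boundary, arXiv:2601.15010.

\bibitem{DIT} M.M. Disconzi, M. Ifrim, and D. Tataru, The relativistic Euler equations with a physical vacuum boundary: Hadamard local well-posedness, rough solutions, and continuation criterion, Arch. Ration. Mech. Anal. 245 (2022), 127--182.

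\bibitem{FS} J.L. Friedman and N. Stergioulas, \emph{Rotating relativistic stars}, Cambridge Univ. Press, 2013.

\bibitem{GMST} J. Garriga, X. Montes, M. Sasaki, and T. Tanaka, Canonical quantization of cosmological perturbations in the one-bubble open universe, Nuclear Phys. B 513 (1998), 343--374.

\bibitem{GT} D. Gilbarg and N.S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{Gr} A. Grigor'yan, The heat equation on noncompact Riemannian manifolds, Math. USSR-Sb. 72 (1992), 47--77.

\bibitem{HL} M. Had\v zi\'c and Z. Lin, Turning point principle for relativistic stars, Comm. Math. Phys. 387 (2021), 729--759.

\bibitem{HSS} M. Had\v zi\'c, S. Shkoller, and J. Speck, A priori estimates for solutions to the relativistic Euler equations with a moving vacuum boundary, Comm. Partial Differential Equations 44 (2019), 859--906.

\bibitem{Ha} J.B. Hartle, Slowly rotating relativistic stars. I. Equations of structure, Astrophys. J. 150 (1967), 1005--1029.

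\bibitem{He} U. Heilig, On the existence of rotating stars in general relativity, Comm. Math. Phys. 166 (1995), 457--493.

\bibitem{JLM} J. Jang, P.G. LeFloch, and N. Masmoudi, Lagrangian formulation and a priori estimates for relativistic fluid flows with vacuum, J. Differential Equations 260 (2016), 5481--5509.

\bibitem{JMa} J. Jang and T. Makino, On slowly rotating axisymmetric solutions of the Euler--Poisson equations, Arch. Ration. Mech. Anal. 225 (2017), 873--900.

\bibitem{JM} J. Jang and N. Masmoudi, Well-posedness of compressible Euler equations in a physical vacuum, Comm. Pure Appl. Math. 68 (2015), 61--111.

\bibitem{KS} H.P. K\"unzle and J.R. Savage, Equilibrium of slowly rotating relativistic fluids, J. Math. Phys. 21 (1980), 2544--2559.

\bibitem{Li} L. Lichtenstein, Untersuchungen \"uber die Gleichgewichtsfiguren rotierender Fl\"ussigkeiten, deren Teilchen einander nach dem Newtonschen Gesetze anziehen, Math. Z. 36 (1933), 481--562.

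\bibitem{LSW} W. Littman, G. Stampacchia, and H.F. Weinberger, Regular points for elliptic equations with discontinuous coefficients, Ann. Scuola Norm. Sup. Pisa (3) 17 (1963), 43--77.

\bibitem{Ma} T. Makino, On slowly rotating axisymmetric solutions of the Einstein--Euler equations, J. Math. Phys. 59 (2018), 102502.

\bibitem{MRV} M. Mars, B. Reina, and R. Vera, Existence and uniqueness of compact rotating configurations in GR in second order perturbation theory, Adv. Theor. Math. Phys. 26 (2022).

\bibitem{MuA} A.K.M. Masood-ul-Alam, Proof that static stellar models are spherical, Gen. Relativity Gravitation 39 (2007), 55--85.

\bibitem{MAKNP} R. Meinel, M. Ansorg, A. Kleinw\"achter, G. Neugebauer, and D. Petroff, \emph{Relativistic figures of equilibrium}, Cambridge Univ. Press, 2008.

\bibitem{Ra} P.H. Rabinowitz, Some global results for nonlinear eigenvalue problems, J. Functional Analysis 7 (1971), 487--513.

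\bibitem{RR} T. Ramming and G. Rein, Spherically symmetric equilibria for self-gravitating kinetic or fluid models in the nonrelativistic and relativistic case---a simple proof for finite extension, SIAM J. Math. Anal. 45 (2013), 900--914.

\bibitem{RS} A.D. Rendall and B.G. Schmidt, Existence and properties of spherically symmetric static fluid bodies with a given equation of state, Classical Quantum Gravity 8 (1991), 985--1000.

\bibitem{SC} L. Saloff-Coste, \emph{Aspects of Sobolev-type inequalities}, Cambridge Univ. Press, 2002.

\bibitem{SW} W.A. Strauss and Y. Wu, Rapidly rotating stars, Comm. Math. Phys. 368 (2019), 701--721.

\end{thebibliography}

\end{document}
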